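\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\st}{\mathsf t}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\Lin}{\mathcal L}
\newcommand{\N}{\mathcal N}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Large amplitude periodic pulsations of gaseous stars}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct time-periodic, spherically symmetric classical solutions of the three-dimensional isentropic Euler--Poisson system with a physical vacuum boundary, for every adiabatic exponent $\gamma>4/3$ close enough to $4/3$. There is no external force, and the ratio between the largest and the smallest radius of the star can be made arbitrarily large as $\gamma\to4/3$. The equation is quasilinear and degenerate, and it has small divisors. The proof exploits the large parameter $\lambda=(3\gamma-4)^{-1/2}$, which measures the speed of sound against the speed of the pulsation. We straighten the sound rays, invert the linearized operator uniformly in $\lambda$, and run a Nash--Moser scheme. To our knowledge, these are the first non-static radial periodic solutions of this system.
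\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider the isentropic Euler--Poisson system in $\R^3$,
\begin{equation}\label{EP}
\begin{cases}
\partial_\st\rho+\dive(\rho\mathbf u)=0,\\
\rho(\partial_\st\mathbf u+\mathbf u\cdot\nabla\mathbf u)+\nabla p+\rho\nabla\psi=0,\\
\Delta\psi=4\pi\mathsf G\rho,\qquad p=\mathsf K\rho^\gamma ,
\end{cases}
\end{equation}
for the density $\rho$, the velocity $\mathbf u$ and the gravitational potential $\psi$. The gas fills a bounded moving domain, and the square of the sound speed vanishes linearly at its boundary (the \emph{physical vacuum} condition). This is the basic model of a gaseous star. For $6/5<\gamma<2$ its static radial solutions are the Lane--Emden stars \cite{Ch}. They are linearly stable when $\gamma>4/3$ \cite{Lin}, and linear radial oscillations of this kind underlie Eddington's theory of Cepheid variables \cite{Ed}. It is natural to ask whether the nonlinear system has periodic pulsations too. The answer is not obvious, since in a planar isentropic gas every small non-constant periodic wave breaks down in finite time \cite{Lax}.

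We recall some known results. The radial free boundary problem is locally well posed \cite{LXZ}. Lane--Emden stars are nonlinearly unstable for $6/5<\gamma<4/3$ \cite{J14}. For $\gamma>4/3$ they are stable as long as a solution exists \cite{Rein}, and there are global weak solutions, which may contain shocks \cite{CHWY}. At $\gamma=4/3$ there are homologous solutions that expand or collapse \cite{GW}, and expanding ones are stable \cite{HJ}.

The works closest to ours are those of Makino \cite{Ma} and Jang \cite{J16}. Makino constructed true solutions that follow a small linear periodic mode on a given finite time interval, when $\gamma/(\gamma-1)$ is an integer. Jang treated all the relevant exponents, on long but finite intervals. Neither result gives a periodic solution, or a global one. Exact periodic pulsations are classical for a ball of constant density \cite{Ro}, but that model has non-constant entropy and its explicit ansatz does not solve \eqref{EP}. Temple and Young \cite{TY} constructed small periodic sound waves in one dimension, without gravity or vacuum, and again with non-constant entropy.

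Our aim is to construct exact periodic pulsations of \eqref{EP}, with large amplitude. The guiding idea is due to Ciampa, Montalto and Terracina \cite{CMT}, who built large traveling waves of a forced MHD system; see \cite{BFMT,FFM} for developments in rotating fluids. They showed that coefficients which are not small can be treated perturbatively if the linearized operator contains a Diophantine transport with large speed $\lambda$. One straightens the transport, inverts by a Neumann series, and starts a Nash--Moser iteration from an approximate solution whose error is controlled uniformly in $\lambda$. In \cite{CMT} the large speed is imposed by the force. Here it is supplied by the star itself: if $\gamma$ is close to $4/3$, sound is much faster than the pulsation.

\subsection{Main result}
Set
\[
\e:=3\gamma-4>0,\qquad \lambda:=\e^{-1/2},\qquad n:=\frac1{\gamma-1}=\frac3{1+\e}.
\]
We choose units in which $\mathsf K=1/(n+1)$ and the Lane--Emden star has radius $1$ and sound crossing time $\pi$. Thus its density and pressure are $\rho_0=\theta^n$ and $p_0=\theta^{n+1}/(n+1)$, where
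\[
\theta_{rr}+\tfrac2r\theta_r=-4\pi\mathsf G\theta^n,\qquad \theta>0\ \text{on }[0,1),\qquad\theta(1)=0,\qquad \int_0^1\sqrt{n/\theta}\,dr=\pi .
\]
Let $G:=-\theta_r/r>0$, and let $\av G$ be its average for the measure $\rho_0r^4dr$. A radial motion of this star is a flow map $\mathbf x\mapsto\chi(\st,|\mathbf x|)\mathbf x$ on the unit ball. Its Jacobian is $J=\chi^2(\chi+r\chi_r)$ and the density is $\rho_0/J$. In these variables \eqref{EP} reads
\begin{equation}\label{lag}
\chi_{\st\st}+\N(\chi)=0,\qquad \N(\chi):=\frac{\chi^2}{r\rho_0}\,\partial_r\big(p_0J^{-\gamma}\big)+\frac{G}{\chi^{2}}.
\end{equation}
The physical vacuum condition holds when $J$ is Lipschitz and bounded below.

Our solutions follow the oscillator
\begin{equation}\label{ode}
\ddot a_b+\phi(a_b)=0,\qquad a_b(0)=b>1,\quad\dot a_b(0)=0,\qquad \phi(a):=a^{-2}\log a .
\end{equation}
Its potential is $-(1+\log a)/a$, so $a_b$ is periodic, with maximum $b$ and minimum in $(1/e,1)$. Let $T(b)$ be the period and let $S(b):=\int_0^{T(b)}a_b^{-3/2}$. Both functions are real analytic. By conservation of energy,
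\[
T(b)\ge\frac{b-1}{\sqrt2},\qquad S(b)\ge\int_1^b\frac{da}{a\sqrt{2(1+\log a)}},
\]
so neither is constant. Hence $\mathcal Z:=\{b:T'(b)S'(b)=0\}$ is a discrete subset of $(1,\infty)$.

\begin{thm}\label{main}
Let $I\subset(1,\infty)\setminus\mathcal Z$ be a compact interval of positive length. There exist $\e_0,C>0$ such that, for every $\gamma=(4+\e)/3$ with $0<\e<\e_0$, there is a set $I_\e\subset I$ with the following properties.
\begin{enumerate}
\item[(i)] Each subinterval of $I$ of length $C\sqrt\e$ contains uncountably many points of $I_\e$.
\item[(ii)] For each $b\in I_\e$, equation \eqref{lag} has a solution $\chi$ that is even and periodic in $\st$, with minimal period $\mathsf T$. It is a $C^\infty$ function of $(\st,r^2)$ for $0\le r<1$. The functions $\chi,\chi_r,\chi_{rr}$ and all their time derivatives are bounded up to $r=1$, and $\chi,J\ge1/C$. Moreover,
\[
\Big|\chi(\st,r)-a_b\Big(\frac{T(b)}{\mathsf T}\,\st\Big)\Big|\le C\e^{2/3},\qquad|\chi_r|\le C\e,\qquad\Big|\sqrt{\e\av G}\;\mathsf T-T(b)\Big|\le C\e^{2/3}.
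\]
\item[(iii)] Different values of $b$ give different solutions, even up to translations in time.
\end{enumerate}
\end{thm}

The radius of the star is $\chi(\st,1)$, and $\max a_b/\min a_b$ takes every value in $(1,\infty)$. So, for $\gamma$ close enough to $4/3$, the ratio between the extreme radii can be placed as near as we wish to any number larger than $1$. All these solutions have the mass of the Lane--Emden star, exist for all times and never form a shock.

\subsection{Main ideas and strategy of the proof}
For a pure dilation $\chi=a$ we have
\begin{equation}\label{dil}
\N(a)=Ga^{-2}(1-a^{-\e})=\e G\phi(a)+O(\e^2).
\end{equation}
Even a large dilation therefore feels a weak force. Averaging in $r$ gives \eqref{ode} on the time scale $\lambda$, which is the classical homologous approximation. Since $G$ is not constant, this motion forces the acoustic modes, and its harmonics come arbitrarily close to resonance with them.

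\smallskip\noindent
\textbf{Straightening of the sound rays.} The sound speed depends on $\chi_r$ and on time, so the linearized operator differs from a time-independent one at the highest order. We add to the unknowns a change of variables that turns the sound rays into straight lines. We prescribe their slope through the mean number $\beta\sim\lambda$ of round trips per period, and we leave the period free.

\smallskip\noindent
\textbf{Inversion of the linearized operator.} In the new variables the main equation becomes
\[
\alpha^2H_{ss}+\lambda^2AH+VH=f,\qquad\alpha=\lambda/\beta ,
\]
where $A$ is a fixed Sturm--Liouville operator. The potential $V$ is bounded, even at the centre and at the vacuum boundary, but it is not small. For suitable $\beta$, all the acoustic eigenvalues of $\alpha^2\partial_s^2+\lambda^2A$ have modulus at least $c\lambda^{1/2}$, and so a Neumann series absorbs $V$. This is where the mechanism of \cite{CMT} acts. The dilation mode is governed by the linearization of \eqref{ode}.

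\smallskip\noindent
\textbf{The nonlinear scheme.} The condition on $\beta$ does not involve the solution, so no parameter is removed during the iteration. Our norms distinguish the dilation, of size $1$, from the deformation, of size $\e$. All estimates are then uniform in $\lambda$. They also allow for the powers $(1-r)^{n}$, which are not smooth.

\smallskip
Several tools are borrowed. Changes of variables that remove the top order of a periodic small divisor problem appear in \cite{IPT,Ba}. Badly approximable frequencies were used for semilinear wave equations in \cite{LS,BP}. The iteration is of Moser--Zehnder type \cite{Ze}, with a good unknown as in \cite{Al}. Section \ref{sec:ar} uses the potential method for Schmidt games \cite{Sc,FSU}.

\subsection*{Remarks and perspectives}
The theorem has three limitations. It does not reach exponents far from $4/3$, such as $5/3$. The set $I_\e$ that we construct has Lebesgue measure zero. Finally, $\e_0$ depends on $I$, so we do not obtain solutions accumulating at the equilibrium for one fixed $\gamma$. We do not study the stability of the pulsations.

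\subsection*{Outline of the paper}
Section \ref{sec:fs} contains the functional setting. In Section \ref{sec:lin} we change variables and linearize. The linearized system is solved in Sections \ref{sec:wave}--\ref{sec:inv}. Sections \ref{sec:app} and \ref{sec:NM} contain the approximate solution and the iteration. Section \ref{sec:ar} provides the admissible values of $\beta$, and Section \ref{sec:end} concludes the proof.

\section{Function spaces, norms and linear operators}\label{sec:fs}

We write $X\lesssim Y$ if $X\le CY$, where $C$ may depend on $I$ and on the order $k$ of the norms, but not on $b\in I$ or on the small parameter $\e$.

\subsection{Norms}
Let $\T=\R/2\pi\Z$. For $y\in(0,1)$ put
\[
w:=y(1-y),\qquad\eta:=\log\frac y{1-y},\qquad\text{so that}\quad\partial_\eta=w\,\partial_y .
\]
For real functions on $\T\times(0,1)$, $k\ge0$ and $i=1,2$, define
\begin{gather*}
\|u\|_{0,k}:=\sum_{j+l\le k}\sup|\partial_s^j\partial_\eta^lu|,\\
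\|u\|_{i,k}:=\|u\|_{0,k}+\|u_y\|_{i-1,k},\qquad |u|_{i,k}:=\|u\|_{0,k}+\e^{-1}\|u_y\|_{i-1,k}.
\end{gather*}
Let $\A_i$ and $\B_i$ be the spaces on which all the norms $\|\cdot\|_{i,k}$, respectively $|\cdot|_{i,k}$, are finite. They coincide as sets, but the statement ``bounded in $\B_i$'' means that the dependence on $y$ has size $\e$. Superscripts $\rm ev$ and $\rm odd$ refer to the parity in $s$.

\begin{lem}\label{spaces}
The following hold uniformly in $\e$.
\begin{enumerate}
\item[(i)] Each of these scales satisfies the interpolation inequalities and the usual tame estimates for products and for composition with smooth functions.
\item[(ii)] With the loss of at most one unit in $k$, the operators $\partial_s,\partial_\eta$ preserve each scale, and multiplication by $w$ maps $\A_{i-1}$ to $\A_i$.
\item[(iii)] Multiplication by $\e$ is bounded from $\A_i$ to $\B_i$. If $\bar u(s)$ is an average of $u$ in $y$, then $\|u-\bar u\|_{i,k}\lesssim\e|u|_{i,k}$.
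\item[(iv)] On $\A_1$ and $\B_2$ there are smoothing operators $S_N$ that preserve parity. In the respective norms they satisfy $\|S_Nu\|_{k+j}\lesssim N^j\|u\|_k$ and $\|u-S_Nu\|_k\lesssim N^{-j}\|u\|_{k+j}$ for $j\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
The norm $\|\cdot\|_{0,k}$ is the $C^k$ norm on $\T\times\R$ in the variables $(s,\eta)$. This and the Leibniz rule give (i). Item (ii) follows from $\partial_y(wu)=(1-2y)u+\partial_\eta u$. Integration in $y$ from $1/2$ is bounded for $\|\cdot\|_{0,k}$, which gives (iii). It also shows that $|u|_{2,k}$ is equivalent to the sum of the $C^k$ norms of $u(\cdot,\frac12)$, $\e^{-1}u_y(\cdot,\frac12)$ and $\e^{-1}u_{yy}$. To get (iv), mollify these three functions with even kernels whose Fourier transforms equal $1$ near the origin. The case of $\A_1$ is the same.
\end{proof}

\subsection{The Lane--Emden coefficients}
We replace $r$ by
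\[
y:=\sin^2(z/2),\qquad z:=\int_0^r\sqrt{n/\theta}\,dr'\in[0,\pi].
\]
Then $(\theta/n)\,y_r^2=w$. Define $M$ by $\rho_0r^4dr=M\,dy$, and put $A:=-M^{-1}\partial_y(Mw\,\partial_y)$.

\begin{lem}\label{coef}
We have $M=y^{3/2}(1-y)^ne^{2\sigma_0}$ and $J=\chi^3+c_1y\chi^2\chi_y$, and
\begin{equation}\label{Nexp}
N(\chi):=\e^{-1}\N(\chi)=G\phi(\chi)+\lambda^2\chi^{-3}A\chi+\e F\big(\mathbf c,\chi,\lambda^2\chi_y,\lambda^2w\chi_{yy},\e\big).
\end{equation}
Here $F$ is smooth, and $G$, $\sigma_0$, $c_1$ and the components of $\mathbf c$ are functions of $y$ that are bounded in $\A_1$. The linearization is
\begin{equation}\label{Nlin}
N'(\chi)h=-\lambda^2M^{-1}\partial_y(MwKh_y)+Ph,
\end{equation}
where
\[
K=\chi^4J^{-\gamma-1},\qquad P=G\phi'(\chi)-3\lambda^2\chi^{-4}A\chi+\e\,\partial_\chi F .
\]
\end{lem}

\begin{proof}
Put $x=r^2$, so that $4x\theta_{xx}+6\theta_x=-4\pi\mathsf G\theta^n$. The solution depends continuously on $n\in[2,3]$, is analytic near $x=0$, and has $\theta_x<0$ on $[0,1]$. Near $x=1$ write
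\[
\theta=(1-x)\vartheta,\qquad\vartheta(x)=-\int_0^1\theta_x\big(1-v(1-x)\big)\,dv>0 .
\]
If $k$ derivatives $(1-x)\partial_x$ of $\theta_x$ are bounded, the same holds for $\vartheta$, for $\theta^n$, and by the equation for $\theta_{xx}$. This gives $k+1$ such derivatives of $\theta_x$. Hence $G=-2\theta_x$ and $\vartheta$ are bounded in $\A_1$ as functions of $x$.

Next,
\[
z=\sqrt x\int_0^1\sqrt{\frac n{\theta(v^2x)}}\,dv,\qquad \pi-z=\sqrt{1-x}\int_0^1\sqrt{\frac n{x'\vartheta(x')}}\,dv,\quad x':=1-v^2(1-x).
\]
So $y/x$, $(1-y)/(1-x)$ and $y_x=\frac12\big(nw/(x(1-x)\vartheta)\big)^{1/2}$ are bounded in $\A_1$ and bounded below. In particular the variables $x$ and $y$ define the same spaces $\A_0,\A_1$, and $M$ has the stated form. Also $r\partial_r=c_1y\partial_y$ and $\frac{\theta}{(n+1)r}\partial_r=c_2(1-y)\partial_y$, with $c_1,c_2$ bounded in $\A_1$. Therefore
\[
\N(\chi)=\chi^2\big(c_2(1-y)\partial_yJ^{-\gamma}-GJ^{-\gamma}\big)+G\chi^{-2}
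\]
is a smooth function of $\e$, of $(\chi,\chi_y,w\chi_{yy})$ and of $(y,G,c_1,\partial_\eta c_1,c_2)$.

For the measure $\rho_0r^4dr$, the map $\N$ is the gradient of $\int\big(np_0J^{1-\gamma}r^2-\rho_0r^4G/\chi\big)dr$. So $\N'(\chi)$ is formally symmetric. Its leading term is $-(\theta/n)Kh_{rr}$. This proves \eqref{Nlin} with $P=N'(\chi)1$. For a constant $\chi=a$ we have $K=a^{-3-\e}$. Taylor expansion in $(\chi_y,w\chi_{yy})$ and \eqref{dil} now give \eqref{Nexp} and the formula for $P$.
\end{proof}

\subsection{Two Sturm--Liouville operators}
Let $\varrho$ be one of the weights $M$ and $M_*:=w^{-1/2}$, and set
\[
\D_\varrho u:=\varrho^{-1}\partial_y(\varrho wu),\qquad A_\varrho:=-\D_\varrho\partial_y .
\]
Thus $A_M=A$, and $\D_\varrho-\partial_\eta$ is multiplication by a function bounded in $\A_1$. We abbreviate
\[
\D:=\D_{M_*}=\partial_\eta+\tfrac12-y,\qquad A_*:=A_{M_*}.
\]
The averages in $y$ for the weights $M$ and $M_*$ are denoted by $\av\cdot$ and $\av\cdot_*$. For $u\in\A_0$, the function $\D_\varrho u$ has zero $\varrho$-average. We realize $A_\varrho$ on $L^2(\varrho\,dy)$ by closing the form $\int\varrho wu_y^2$ on Lipschitz functions. Testing with such functions shows that $A_\varrho u=f$ implies
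\begin{equation}\label{flux}
\varrho wu_y=-\int_0^y\varrho f=\int_y^1\varrho f .
\end{equation}

\begin{lem}\label{SL}
(i) Let $i\in\{0,1\}$ and let $f\in\A_i$ have zero $\varrho$-average. Then $\D_\varrho u=f$ has exactly one bounded solution, and $\|u\|_{i,k}\lesssim\|f\|_{i,k}$.

(ii) Both operators have discrete spectrum, and their kernel consists of the constants. The other eigenvalues are $j^2$ for $A_*$ and $\mu_j^2$ for $A$, with $j\ge1$, where
\begin{equation}\label{weyl}
j\lesssim\mu_j\lesssim j,\qquad|\mu_j-j-d|\lesssim1/j,\qquad d:=(2n+5)/4 .
\end{equation}
\end{lem}

\begin{proof}
(i) Near $y=0$ write $\varrho=y^{\nu-1}\tilde\varrho$, where $\nu>0$ and $\tilde\varrho$ is positive and of class $\A_1$. Then
\[
u(y)=\frac1{(1-y)\tilde\varrho(y)}\int_0^1v^{\nu-1}(\tilde\varrho f)(vy)\,dv .
\]
The operator $y\partial_y$ passes under the integral, and $\partial_y$ does so with a factor $v$. Near $y=1$ we integrate from $1$ instead. Uniqueness holds because $1/(\varrho w)$ is unbounded.

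(ii) For the weight $y^{\nu_0-1}(1-y)^{\nu_1-1}$, the eigenfunctions are the Jacobi polynomials and the eigenvalues are $j(j+\nu_0+\nu_1-1)$. This settles $A_*$. Let $A_J$ be the operator with $\nu_0=5/2$ and $\nu_1=n+1$. Multiplication by $e^{\sigma_0}$ conjugates $A$ to $A_J-e^{-\sigma_0}(A_Je^{\sigma_0})$. The potential is bounded since $\sigma_0\in\A_1$, so $\mu_j^2=j(j+2d)+O(1)$ by the min-max principle. The two weights are comparable, so the same principle gives $j\lesssim\mu_j\lesssim j$.
\end{proof}

\section{The linearized operator}\label{sec:lin}

\subsection{The equations in acoustic coordinates}
Fix $b\in I$ and define
\[
\omega_0:=\frac{2\pi\sqrt{\av G}}{T(b)},\qquad\alpha:=\frac{2\pi\sqrt{\av G}}{S(b)},\qquad\beta:=\frac\lambda\alpha,\qquad a(t):=a_b\Big(\frac{T(b)}{2\pi}t\Big).
\]
Then $a$ is even and $2\pi$-periodic, and
\begin{equation}\label{aeq}
\omega_0^2a_{tt}+\av G\phi(a)=0 .
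\end{equation}
Let $t_0(s)$ solve $t_0'=(\omega_0/\alpha)\,a(t_0)^{3/2}$ with $t_0(0)=0$. By the choice of $\alpha$, the function $t_0(s)-s$ is odd and $2\pi$-periodic. When $a$ is regarded as a function of $s$, it means $a(t_0(s))$. Until Section \ref{sec:ar} we assume the \emph{non-resonance condition}
\begin{equation}\label{NR}
\dist(\beta j,\Z)\ge\frac{\lambda^{-1/2}}j,\qquad\dist(\beta\mu_j,\Z)\ge\frac{\lambda^{-1/2}}j\qquad\text{for all }j\ge1 .
\end{equation}

In the time $t=\sqrt\e\,\omega\st$, equation \eqref{lag} becomes $\omega^2\chi_{tt}+N(\chi)=0$, and we seek $2\pi$-periodic solutions. From now on we call the old variables $(t,Y)$, put $W:=Y(1-Y)$, and write $\chi^\flat(t,Y)$ for the old unknown. We introduce new variables $(s,y)$ through a map $\Psi(s,y)=(t,Y)$ of the form
\[
t=s+\tau(s,y),\qquad\Xi:=\log\frac Y{1-Y}=\eta+\e\zeta(s,y),
\]
and we set $\chi:=\chi^\flat\circ\Psi$. The unknown is
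\[
U=(\chi,\tau,\zeta,\omega)\in\B_2^{\rm ev}\times\B_2^{\rm odd}\times\A_1^{\rm ev}\times\R,\qquad\|U\|_k:=|\chi|_{2,k}+|\tau|_{2,k}+\|\zeta\|_{1,k}+|\omega| .
\]
In Sections \ref{sec:lin}--\ref{sec:inv} we make the ansatz
\begin{equation}\label{ans}
\|U\|_{2m}\le C_*,\qquad\|\chi-a\|_{0,2m}+|t-t_0|_{2,2m}+|\omega-\omega_0|\le\delta .
\end{equation}
Here $m$ is a large absolute integer that bounds the finitely many losses of derivatives below. The constant $C_*$ is arbitrary, the implicit constants may depend on it, and $\delta$ and $\e$ are small in terms of $C_*$ and $I$. Under \eqref{ans}, $\Psi$ is a local diffeomorphism of $\T\times\R$ at bounded distance from the identity, and hence a diffeomorphism.

A linear map $f\mapsto h$ that depends on $U$ is called \emph{tame} if, in the norms of the relevant scales,
\[
\|h\|_k\lesssim\|f\|_{k+m}+\|U\|_{k+m}\|f\|_m\qquad\text{for all }k .
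\]
A map $X(U)$ is called \emph{regular} if $\|X\|_k\lesssim1+\|U\|_{k+m}$, its differential is tame, and $\|d^2X[Z,Z]\|_0\lesssim\|Z\|_m^2$. Unless another norm is named, $O(\e)$ denotes $\e$ times a regular map with values in $\A_1$.

Let $D_t,D_Y$ and $D_\Xi=WD_Y$ be the old coordinate derivatives expressed in the new variables. We evaluate $K$ and $P$ on $\chi^\flat$ and compose them with $\Psi$. The sound rays are the characteristics of the tensor
\[
\mathfrak g:=\e\omega^2D_t\otimes D_t-WK\,D_Y\otimes D_Y .
\]
Define $\Theta,R_1,R_2$ by $\mathfrak g=\Theta\,\mathcal C$, where
\begin{equation}\label{C}
\mathcal C=\e(\alpha^2+R_1)\,\partial_s\otimes\partial_s+\e R_2\,(\partial_s\otimes\partial_\eta+\partial_\eta\otimes\partial_s)-w^{-1}\partial_\eta\otimes\partial_\eta .
\end{equation}
We shall solve
\[
\F(U):=(R_0,R_1,R_2)=0,\qquad R_0:=\big(\omega^2\chi^\flat_{tt}+N(\chi^\flat)\big)\circ\Psi ,
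\]
and we put $\|\F\|_k:=\|R_0\|_{1,k}+|R_1|_{1,k}+\|R_2\|_{1,k}$. Finally, let $\Delta$ be the Jacobian of $(s,\eta)\mapsto(t,\Xi)$, and define $\sigma$ by
\[
M(y)\,w\,e^{2\sigma}=M(Y)\,W\Delta\,\Theta .
\]

\begin{lem}\label{reg}
The map $\F$ is regular with values in $\A_1^{\rm ev}\times\B_1^{\rm ev}\times\A_1^{\rm odd}$. The maps $\Theta,\sigma$ are regular in $\B_1^{\rm ev}$, and $P$ is regular in $\A_1^{\rm ev}$. Moreover,
\begin{gather}
\Theta=\chi^{-3}+O(\e),\qquad e^{2\sigma}=t_s\chi^{-3}+O(\e),\label{e1}\\
R_1=\omega^2\chi^3t_s^{-2}-\alpha^2+O(\e),\qquad R_2=\lambda^2t_y/t_s+O(\e),\label{e2}\\
\lambda^2(A\chi^\flat)\circ\Psi=-\D_M(\lambda^2D_Y\chi)+O(\e).\label{e3}
\end{gather}
\end{lem}

\begin{proof}
Since $Y=ye^{\e\zeta}/(1-y+ye^{\e\zeta})$, the ratios $Y/y$ and $(1-Y)/(1-y)$ are $1+O(\e)$. If $c(y)$ is bounded in $\A_1$, then $c(Y)=c(y)+O(\e)$. Indeed, $c$ and $c_y$ are functions of $\eta$ with bounded derivatives, which we evaluate at $\eta+\e\zeta$. Also $Y_y=(W/w)(1+\e\zeta_\eta)$, and differentiation in $\zeta$ replaces $c$ by $\e\,\partial_\eta c$.

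We have $\Delta=t_s(1+\e\zeta_\eta)-\e t_\eta\zeta_s=t_s+O(\e)$, and
\[
D_t=\frac{(1+\e\zeta_\eta)\partial_s-\e\zeta_s\partial_\eta}\Delta,\qquad D_\Xi=\frac{t_s\partial_\eta-t_\eta\partial_s}\Delta,\qquad D_Y=\frac wW\,\frac{t_s\partial_y-t_y\partial_s}\Delta .
\]
By Lemma \ref{spaces}, the quantities $D_t^2\chi$, $\lambda^2D_Y\chi$ and $\lambda^2WD_Y^2\chi=D_\Xi(\lambda^2D_Y\chi)$ are regular in $\A_1$. By Lemma \ref{coef}, so are $R_0$ and $P$, and $K=\chi^{-3}+O(\e)$. The coefficients of $D_\Xi-\partial_\eta$ are $O(\e)$, which gives \eqref{e3}. With $\Gamma:=Kw/W$, formula \eqref{C} yields
\begin{equation}\label{expl}
\begin{gathered}
\Delta^2\Theta=\Gamma t_s^2-\e^3\omega^2w\zeta_s^2,\qquad
\alpha^2+R_1=\frac{\omega^2(1+\e\zeta_\eta)^2-\lambda^2\Gamma wt_y^2}{\Delta^2\Theta},\\
R_2=\frac{\lambda^2\Gamma t_st_y-\e\omega^2(1+\e\zeta_\eta)\zeta_s}{\Delta^2\Theta}.
\end{gathered}
\end{equation}
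As $t_y=O(\e)$ and $M(Y)/M(y)=1+O(\e)$, we obtain \eqref{e1} and \eqref{e2}. Regularity in $\B_1$ follows from these expansions and Lemma \ref{spaces}(iii). The parities can be read from the formulas.
\end{proof}

\subsection{Linearization}
Given $h\in\B_2^{\rm ev}$, $p\in\B_2^{\rm odd}$, $q\in\A_1^{\rm ev}$ and $\hat\omega\in\R$, consider the vector field $\xi:=p\,\partial_s+\e q\,\partial_\eta$ and the increment
\begin{equation}\label{Z}
Z:=\big(h+\xi\chi,\ \ t_sp+\e t_\eta q,\ \ \zeta_sp+(1+\e\zeta_\eta)q,\ \ \hat\omega\big).
\end{equation}
By Lemma \ref{spaces}(ii), $Z$ lies in the space of the unknowns and depends tamely on $(h,p,q,\hat\omega)$. It changes $\Psi$ by $D\Psi\,\xi$, and it changes $\chi^\flat$ by $h\circ\Psi^{-1}$. Let $k_i(h,\hat\omega)$ be the derivative of $R_i$ in the direction $(h,0,0,\hat\omega)$, for $i=1,2$. Define
\begin{equation}\label{L}
\Lin h:=\alpha^2(h_{ss}+2\sigma_sh_s)+\lambda^2(Ah-2w\sigma_yh_y)+\Theta^{-1}Ph .
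\end{equation}

\begin{lem}\label{linear}
We have
\begin{align*}
dR_0\,Z&=\Theta\Lin h+2\omega\hat\omega D_t^2\chi+E_0,\\
dR_1\,Z&=-2\alpha^2(p_s-\e\D q)+k_1(h,\hat\omega)+E_1,\\
dR_2\,Z&=\lambda^2p_y-\e\alpha^2q_s+k_2(h,\hat\omega)+E_2,
\end{align*}
where $E=(E_0,E_1,E_2)$ satisfies $\|E\|_0\lesssim\|\F(U)\|_m\big(|h|_{2,m}+|p|_{2,m}+\|q\|_{1,m}\big)$.
\end{lem}

\begin{proof}
Both $R_0$ and $\mathfrak g$ are pull-backs by $\Psi$. Their variation is the Lie derivative along $\xi$ plus the variation at fixed $\Psi$.

By \eqref{Nlin}, $(\omega^2\partial_t^2+N')h$ equals $Ph$ plus $\lambda^2$ times the divergence of $\mathfrak g\,dh$ for the measure $M(Y)\,dt\,dY=M(Y)W\Delta\,ds\,d\eta$. By \eqref{C} and the definition of $\sigma$, this gives the first formula with
\[
E_0=\xi R_0+\Theta e^{-2\sigma}\Big(\partial_s\big(e^{2\sigma}(R_1h_s+R_2h_\eta)\big)+\D_M\big(e^{2\sigma}R_2h_s\big)\Big).
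\]

The Lie derivative of $\mathcal C$ has components $c^{ij}=\xi\mathcal C^{ij}-\mathcal C^{lj}\partial_l\xi^i-\mathcal C^{il}\partial_l\xi^j$, that is,
\begin{align*}
\lambda^2c^{ss}&=\xi R_1-2(\alpha^2+R_1)p_s-2R_2p_\eta,\\
\lambda^2c^{s\eta}&=\xi R_2+\lambda^2p_y-\e(\alpha^2+R_1)q_s-R_2(p_s+\e q_\eta),\\
wc^{\eta\eta}&=2\e\D q-2\e^2wR_2q_s .
\end{align*}
The functions $R_1,R_2$ depend only on the conformal class of $\mathfrak g$. So their variations along $\xi$ are $\lambda^2c^{ss}+(\alpha^2+R_1)wc^{\eta\eta}$ and $\lambda^2c^{s\eta}+R_2wc^{\eta\eta}$. Let $E_1,E_2$ collect the terms that contain $R_1$ or $R_2$. In $E_1$, each occurrence of $R_2$ or $q$ comes with a factor $\e$ or with $p_\eta=wp_y$, which has size $\e$. Hence $E_1$ is bounded in $\B_1$ as claimed. The bounds on $E_0$ and $E_2$ follow from Lemma \ref{spaces}.
\end{proof}

\section{Inversion of the wave operator}\label{sec:wave}

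The substitution $H=e^\sigma h$ removes the first order terms of $\Lin$:
\begin{equation}\label{liou}
e^\sigma\Lin h=\alpha^2H_{ss}+\lambda^2AH+VH,\qquad V:=\Theta^{-1}P-e^{-\sigma}(\alpha^2\partial_s^2+\lambda^2A)e^\sigma .
\end{equation}
Since $\sigma$ is regular in $\B_1$, the potential $V$ is regular in $\A_0^{\rm ev}$. In particular it is bounded, uniformly in $\lambda$.

\subsection{The dilation mode}
Define $\sigma_b(s)$ by $e^{2\sigma_b}=t_0'a^{-3}$, and set
\[
\mathcal H_0:=\alpha^2\partial_s^2+V_0,\qquad V_0:=\av Ga^3\phi'(a)-\alpha^2e^{-\sigma_b}(e^{\sigma_b})_{ss}.
\]
Since $e^{2\sigma_b}$ is a constant multiple of $1/t_0'$, with $\partial_t=(t_0')^{-1}\partial_s$ we have
\begin{equation}\label{hill}
\mathcal H_0(e^{\sigma_b}h)=e^{\sigma_b}a^3\big(\omega_0^2\partial_t^2+\av G\phi'(a)\big)h .
\end{equation}

\begin{lem}\label{lemhill}
We have $\sup|\av V-V_0|\lesssim\e+\delta$. The operators $\mathcal H_0$ and $\alpha^2\partial_s^2+\av V$ have uniformly bounded inverses from $L^2_{\rm ev}(\T)$ to $H^2_{\rm ev}(\T)$.
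\end{lem}

\begin{proof}
We have $-\lambda^2e^{-\sigma}Ae^\sigma=\D_M(\lambda^2\sigma_y)+\lambda^2w\sigma_y^2$, and the last term has size $\e$. By the formula for $P$, \eqref{e1}, \eqref{e3} and \eqref{ans},
\[
V=Ga^3\phi'(a)-\alpha^2e^{-\sigma_b}(e^{\sigma_b})_{ss}+\D_M\big(3a^{-1}\lambda^2D_Y\chi+\lambda^2\sigma_y\big)
\]
up to an error bounded by $C(\e+\delta)$. The last term has zero average, which proves the first claim.

The even solutions of $\ddot h+\phi'(a_b)h=0$ are the multiples of $\partial_ba_b$. Differentiating $\dot a_b(T(b))=0$ in $b$ gives $(\partial_b\dot a_b)(T(b))=\phi(b)T'(b)\ne0$, so $\partial_ba_b$ is not $T(b)$-periodic. By \eqref{hill} and the Fredholm alternative, $\mathcal H_0$ is invertible on even functions. The bound is uniform because $I$ is compact, and it survives a small perturbation of the potential.
\end{proof}

\subsection{The acoustic modes}

\begin{lem}\label{wave}
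Each of the equations
\begin{align*}
\alpha^2H_{ss}+\lambda^2AH+VH&=f,\qquad f\in\A_0^{\rm ev},\\
\alpha^2H_{ss}+\lambda^2A_*H&=f,\qquad f\in\A_0^{\rm odd},
\end{align*}
has a solution with the parity of $f$, and $f\mapsto H$ is tame from $\A_0$ to $\B_1$.
\end{lem}

\begin{proof}
We give the proof for the first equation. For the second, replace $M,\mu_j,V$ by $M_*,j,0$, and note that $\alpha^2\partial_s^2$ is invertible on odd functions. Let $[H]_k$ be the norm of $H^k(\T;L^2(M\,dy))$.

\smallskip\noindent
\emph{Step 1: the Neumann series.} For $j\ge1$ and $l\ge0$, conditions \eqref{NR} and \eqref{weyl} give
\[
|\alpha^2l^2-\lambda^2\mu_j^2|=\alpha^2\,|l-\beta\mu_j|\,(l+\beta\mu_j)\ge\alpha^2\,\frac{\lambda^{-1/2}}j\,\beta\mu_j\gtrsim\lambda^{1/2}.
\]
So, on functions with zero average in $y$, the self-adjoint operator $\mathcal W:=\alpha^2\partial_s^2+\lambda^2A$ has an inverse of norm at most $C\lambda^{-1/2}$. Write $H=\av H+H^\perp$. The equation is equivalent to
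\[
(\alpha^2\partial_s^2+\av V)\av H=\av{f-VH^\perp},\qquad H^\perp=\mathcal W^{-1}(f-VH)^\perp .
\]
Solve the first equation by Lemma \ref{lemhill} and insert the result into the second. The map obtained is a contraction in $H^\perp$ with constant $C\lambda^{-1/2}$. Hence there is a unique even solution, and $[H]_0\lesssim[f]_0$.

\smallskip\noindent
\emph{Step 2: time derivatives.} Let $\Lambda$ be the Fourier multiplier in $s$ with symbol $\Lambda(l)=\min(1+|l|,L)^k$. It is bounded, preserves parity and commutes with $\mathcal W$. Uniformly in $L$,
\[
|\Lambda(l)-\Lambda(l')|\lesssim|l-l'|(1+|l'|)^{k-1}+|l-l'|^k .
\]
Thus the commutator of $\Lambda$ and $V$, applied to $H$, has norm at most a constant times $\|V\|_{0,3}[H]_{k-1}+\|V\|_{0,k+2}[H]_0$. Apply Step 1 to $\Lambda H$ and let $L\to\infty$. By induction $[H]_k$ is finite, and interpolation gives
\[
[H]_k\lesssim[f]_k+\|V\|_{0,k+2}[f]_0 .
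\]

\smallskip\noindent
\emph{Step 3: uniform bounds in $y$.} We have $AH=\e g$ with $g:=f-VH-\alpha^2H_{ss}$. We use \eqref{flux}, integrating from the nearer endpoint, for functions of $y$ with values in $H^k(\T)$. Let $|\cdot|$ denote the norm of $H^k(\T)$. By the Cauchy--Schwarz inequality, $|H_y|\lesssim w^{-2}[g]_k$, because the exponents $5/2$ and $n+1$ of $Mw$ are at most $4$. Hence $|H|$ is bounded by a tame multiple of $w^{-1}$.

These exponents are also at least $5/2$. So for $0\le\nu\le1$, a bound $w^{-\nu}$ on $|g|$ gives a bound $w^{-\nu}$ on $|H_y|$. We apply this with $\nu=1$, then $\nu=1/2$, then $\nu=0$, integrating in $y$ after each application. Each round costs two time derivatives and one tame product with $V$. We obtain tame bounds for $\sup|\partial_s^kH|$ and $\sup|\partial_s^kH_y|$. For the weight $M_*$, the first estimate is $|H_y|\lesssim w^{-1/4}[g]_k$, and only the round $\nu=0$ is needed.

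\smallskip\noindent
\emph{Step 4: derivatives in $\eta$.} The equation can be written as
\[
H_{\eta\eta}+(\partial_\eta\log M)H_\eta=-\e wg .
\]
For $i+j+2\le k$, it expresses $\partial_s^i\partial_\eta^{j+2}H$ as $\e\alpha^2w\,\partial_s^{i+2}\partial_\eta^jH$ plus terms bounded by
\[
C\big(\|H\|_{0,k-1}+\|f\|_{0,k}+\|V\|_{0,k}\|H\|_{0,0}\big).
\]
Step 3 covers the derivatives with at most one $\partial_\eta$. Induction on $j$ and $k$, followed by interpolation, shows that $f\mapsto H$ is tame in $\A_0$. Finally $\D_MH_y=-\e g$, so Lemma \ref{SL}(i) gives $\|H_y\|_{0,k}\lesssim\e\|g\|_{0,k}$.
\end{proof}

\begin{prop}\label{invL}
The equation $\Lin h=f$ has a solution operator that is tame from $\A_1^{\rm ev}$ to $\B_2^{\rm ev}$. If $h_*(s)$ is the even periodic solution of $a^3(\omega_0^2\partial_t^2+\av G\phi'(a))h_*=\av f$, then
\begin{equation}\label{lead}
\sup|h-h_*|\lesssim(\e+\delta)\|f\|_{1,m}.
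\end{equation}
\end{prop}

\begin{proof}
By \eqref{liou} and Lemma \ref{wave}, $h=e^{-\sigma}H$ is tame in $\B_1$. By \eqref{L},
\[
\D_Mh_y=-\e\big(f-\alpha^2(h_{ss}+2\sigma_sh_s)+2w(\lambda^2\sigma_y)h_y-\Theta^{-1}Ph\big).
\]
The bracket is tame in $\A_1$, since multiplication by $w$ maps $\A_0$ to $\A_1$. Lemma \ref{SL}(i) now gives the bound in $\B_2$.

Averaging \eqref{liou} in $y$ gives
\[
\mathcal H_0\av H=\av{e^\sigma f}+(V_0-\av V)\av H-\av{VH^\perp}.
\]
We have $\sup|H^\perp|\lesssim\e\|f\|_{1,m}$ and $\sup|\sigma-\sigma_b|\lesssim\e+\delta$. So \eqref{lead} follows from Lemma \ref{lemhill} and \eqref{hill}.
\end{proof}

\section{Inversion of the transport equations}\label{sec:tr}

The next lemma provides the correction of the coordinates. In the variable $z=2\arcsin\sqrt y$, the system \eqref{CR} is a pair of transport equations along the directions $\alpha\partial_s\pm\lambda\partial_z$.

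\begin{lem}\label{transport}
Let $f_1\in\B_1^{\rm ev}$ and $f_2\in\A_1^{\rm odd}$, with $\int_\T\av{f_1}_*\,ds=0$. Then
\begin{equation}\label{CR}
p_s-\e\D q=f_1,\qquad\lambda^2p_y-\e\alpha^2q_s=f_2
\end{equation}
has a solution $(p,q)\in\B_2^{\rm odd}\times\A_1^{\rm ev}$ that depends tamely on $(f_1,f_2)$.
\end{lem}

\begin{proof}
Use Lemma \ref{wave} to solve
\begin{equation}\label{peq}
\alpha^2p_{ss}+\lambda^2A_*p=\alpha^2\partial_sf_1-\D f_2 .
\end{equation}
The right-hand side is in $\A_1^{\rm odd}$. So Lemma \ref{SL}(i) improves the bound on $p$ from $\B_1$ to $\B_2$, as in Proposition \ref{invL}.

Averaging \eqref{peq} shows that $\av{p_s-f_1}_*$ does not depend on $s$. Its integral over $\T$ vanishes, so it is zero. By Lemma \ref{spaces}(iii), $\lambda^2(p_s-f_1)$ is then tame in $\A_1$. Let $q$ be the bounded solution of $\D q=\lambda^2(p_s-f_1)$. The first equation in \eqref{CR} holds, and \eqref{peq} becomes $\D(\lambda^2p_y-\e\alpha^2q_s-f_2)=0$. The uniqueness in Lemma \ref{SL}(i) gives the second equation.
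\end{proof}

\section{Approximate inversion of the linearized operator}\label{sec:inv}

\begin{prop}\label{inverse}
Assume \eqref{NR} and \eqref{ans}, and write $\F=\F(U)$. After enlarging $m$, there is an increment $Z$ such that, for all $k$,
\begin{equation}\label{appinv}
\|Z\|_k\lesssim\|\F\|_{k+m}+\|U\|_{k+m}\|\F\|_m,\qquad\|\F+d\F(U)Z\|_0\lesssim\|\F\|_{2m}^2 .
\end{equation}
\end{prop}

\begin{proof}
By Proposition \ref{invL}, solve
\[
\Lin h_0=-\Theta^{-1}R_0,\qquad\Lin h_1=-2\omega\Theta^{-1}D_t^2\chi ,
\]
and set $h=h_0+\hat\omega h_1$. We want to apply Lemma \ref{transport} with
\[
f_1=\frac{R_1+k_1(h,\hat\omega)}{2\alpha^2},\qquad f_2=-R_2-k_2(h,\hat\omega).
\]
The condition on the mean of $f_1$ is a scalar linear equation for $\hat\omega$. Its coefficient is a multiple of $\kappa_*:=\int_\T\av{k_1(h_1,1)}_*\,ds$, and we claim that $|\kappa_*|\gtrsim1$.

Since $T'\neq0$ on $I$, we may regard $b$, and thus $a(t)$, as a function of $\omega_0$, with $\av G$ fixed. Differentiating \eqref{aeq} gives
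\[
\big(\omega_0^2\partial_t^2+\av G\phi'(a)\big)\partial_{\omega_0}a=-2\omega_0a_{tt}.
\]
By \eqref{lead}, $h_1$ differs from $(\partial_{\omega_0}a)(t_0(s))$ by at most $C(\e+\delta)$. Now use \eqref{e2}, the identity $\omega_0^2a^3=\alpha^2(t_0')^2$, and $ds=(\alpha/\omega_0)a^{-3/2}dt$. Up to an error $C(\e+\delta)$, the number $\kappa_*$ equals
\[
\alpha^2\int_\T\Big(\frac2{\omega_0}+\frac{3\,\partial_{\omega_0}a}a\Big)ds=-2\alpha^3\frac d{d\omega_0}\int_0^{2\pi}\frac{dt}{\omega_0\,a^{3/2}}=-\frac{2\alpha^3}{\sqrt{\av G}}\,S'(b)\,\frac{db}{d\omega_0}.
\]
This is bounded away from zero on $I$, which proves the claim.

Thus $\hat\omega$, $h$, and then $(p,q)$, are tame linear functions of $\F$. Define $Z$ by \eqref{Z}. Lemma \ref{linear} gives $\F+d\F(U)Z=E$, and \eqref{appinv} follows.
\end{proof}

\section{Construction of an approximate solution}\label{sec:app}

\begin{prop}\label{approx}
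There are $v\in\A_2^{\rm ev}$ and $\zeta\in\A_1^{\rm ev}$, with all norms bounded uniformly in $\e$, such that $U_0:=(a+\e v,\ t_0-s,\ \zeta,\ \omega_0)$ satisfies
\[
\|U_0\|_k\lesssim1,\qquad\|\F(U_0)\|_k\lesssim\e\qquad\text{for all }k .
\]
\end{prop}

\begin{proof}
By Lemma \ref{SL}(i), define $v$ through $\D_Mv_y=a^3\phi(a)(G-\av G)$ and $v(s,\frac12)=0$. For any bounded $\zeta$ we have $t_y=0$ and $\lambda^2D_Y\chi=v_y+O(\e)$. So \eqref{Nexp}, \eqref{e3} and \eqref{aeq} give
\[
R_0=\omega_0^2a_{tt}+G\phi(a)-a^{-3}\D_Mv_y+O(\e)=O(\e),
\]
and \eqref{e2} gives $R_2=O(\e)$.

For $\zeta=0$, formula \eqref{e2} gives $R_1=\e r_1$, with $r_1$ bounded in $\A_1$. This is not yet small in $\B_1$. A bounded $\zeta$ changes $K$ by $O(\e^2)$, and
\[
(W/w)(1+\e\zeta_\eta)^2=1+2\e\D\zeta+O(\e^2).
\]
Hence \eqref{expl} yields $R_1=\e r_1+2\e\alpha^2\D\zeta+O(\e^2)$. Choose $\zeta$ with $2\alpha^2\D\zeta=\av{r_1}_*-r_1$. Then $R_1=\e\av{r_1}_*+O(\e^2)$, and so $|R_1|_{1,k}\lesssim\e$.
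\end{proof}

\section{The Nash--Moser scheme}\label{sec:NM}

Fix $C_*$ larger than $1+\|U_0\|_{2m}$ for all $b\in I$ and all small $\e$, and then fix $\delta$. For small $\e$, the ansatz \eqref{ans} holds on the ball $\mathbb B:=\{\|U-U_0\|_{2m}\le\delta/2\}$.

\begin{prop}\label{NM}
If $\e$ is small and \eqref{NR} holds, then $\F$ has a zero $U$ with $\|U\|_k<\infty$ for all $k$ and $\|U-U_0\|_{2m}\lesssim\e^{2/3}$.
\end{prop}

\begin{proof}
Set $\nu:=4m+2$, $\bar k:=3m(\nu+6)$ and $N_{i+1}:=N_i^{3/2}$. Here $N_0$ is a constant multiple of $\e^{-1/6}$, chosen so that $\|\F(U_0)\|_0\le N_0^{-6}$. Define $U_{i+1}:=U_i+S_{N_i}Z_i$, where $Z_i$ is given by Proposition \ref{inverse} at $U_i$, and $S_N$ acts as the identity on $\hat\omega$. We prove by induction that
\begin{equation}\label{ind}
U_i\in\mathbb B,\qquad\|\F(U_i)\|_0\le N_i^{-6},\qquad1+\|U_i\|_{\bar k+2m}\le N_i^\nu .
\end{equation}
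This is true for $i=0$.

Assume \eqref{ind}. By Lemma \ref{reg}, $\|\F(U_i)\|_{\bar k}\lesssim N_i^\nu$. Interpolation between the indices $0$ and $\bar k$ gives $\|\F(U_i)\|_{3m}\lesssim N_i^{-5}$ and $\|U_i\|_{3m}\lesssim N_i$. Then \eqref{appinv} yields
\begin{equation}\label{Zi}
\|Z_i\|_m\lesssim N_i^{-5},\qquad\|Z_i\|_{2m}\lesssim N_i^{-4},\qquad\|Z_i\|_k\lesssim1+\|U_i\|_{k+2m}\quad\text{for all }k .
\end{equation}
The second bound gives $\|U_{i+1}-U_0\|_{2m}\lesssim N_0^{-4}\lesssim\e^{2/3}$, so $U_{i+1}\in\mathbb B$. The third gives
\begin{equation}\label{high}
1+\|U_{i+1}\|_{k+2m}\le C_kN_i^{2m}\big(1+\|U_i\|_{k+2m}\big).
\end{equation}
Since $2m+\nu+1=3\nu/2$, the last bound in \eqref{ind} propagates when $N_0$ is large. Next, $\F(U_{i+1})$ is the sum of $\F(U_i)+d\F(U_i)Z_i$, of $d\F(U_i)(S_{N_i}Z_i-Z_i)$ and of a Taylor remainder. Therefore
\[
\|\F(U_{i+1})\|_0\lesssim N_i^{-10}+N_i^{m-\bar k+\nu}\lesssim N_i^{-10},
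\]
which implies $\|\F(U_{i+1})\|_0\le N_i^{-9}=N_{i+1}^{-6}$. This closes the induction.

For each $k$ we have $C_k\le N_i$ for large $i$. So \eqref{high} gives $\|U_i\|_{k+2m}\le C_{k,\e}N_i^\nu$, with an exponent independent of $k$. Interpolating with $\|U_{i+1}-U_i\|_{2m}\lesssim N_i^{-4}$ shows that $U_i$ converges in every norm. The limit is a zero of $\F$.
\end{proof}

\section{The set of non-resonant frequencies}\label{sec:ar}

Condition \eqref{NR} fails for almost every $\beta$, so it cannot be obtained from a measure estimate. We use nested intervals instead.

\begin{prop}\label{arith}
Let $C_0\ge1$ and let $\lambda$ be large in terms of $C_0$. Suppose that $j/C_0\le\mu_j\le C_0j$ and $|\mu_j-j-d|\le C_0/j$ for all $j\ge1$ and some $d\in\R$. Then every interval $I_0\subset[0,C_0\lambda]$ of length $1$ contains uncountably many $\beta$ that satisfy \eqref{NR}.
\end{prop}

\begin{proof}
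Put $R:=8^4$, $\kappa_0:=R^{-3}$, $\kappa:=\lambda^{-1/2}$ and $\pi_0:=R^{-3/4}$. In this proof the implicit constants depend only on $C_0$. We must avoid two kinds of open \emph{bad intervals}.
\begin{itemize}
\item The intervals $\{|\beta-p/q|<\kappa_0/q^2\}$, with $p/q$ in lowest terms. Such an interval has generation $k\ge1$ if $R^{k-1}\le4q^2<R^k$.
\item The intervals $\{|\beta\mu_j-l|<\kappa/j\}$, with $j\ge1$ and $l\in\Z$. Their length is at most $2C_0\kappa/j^2$. The generation is $0$ if $j^2<\lambda R$, and it is $k\ge1$ if $\lambda R^k\le j^2<\lambda R^{k+1}$.
\end{itemize}
Call a closed interval $I_k$ of length $R^{-k}$ \emph{good} if
\[
\sum_B\big(|B|/|I_k|\big)^{3/4}\le\pi_0 ,
\]
where $B$ ranges over the bad intervals of generation at most $k$ that meet $I_k$. For $I_0$ the sum is at most
\[
C\sum_{j^2<\lambda R}j\,(\kappa/j^2)^{3/4}\lesssim\kappa^{3/4}\lambda^{1/4}=\lambda^{-1/8},
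\]
so $I_0$ is good.

Let $I_k$ be good, and divide it into $R$ equal closed subintervals. Each $B$ in its sum has length at most $|I_k|/R$, so it meets at most two of them. The contributions of these $B$ to the $R$ new sums add up to at most $2R^{3/4}\pi_0$. Hence, for at least $R/2$ subintervals, the contribution is at most $\pi_0/2$. Let $I'$ be one of these. We show that generation $k+1$ adds at most $\pi_0/2$, so that $I'$ is good.

\emph{First kind.} The centres of these intervals are more than $4|I'|$ apart, and their lengths are at most $8\kappa_0R|I'|$. At most one of them meets $I'$, and it contributes at most $(8\kappa_0R)^{3/4}\le\pi_0/4$.

\emph{Second kind.} Fix $\beta_0\in I'$, and set $Q:=(\lambda R^{k+1})^{1/2}$ and $Q':=(\kappa_0R^k)^{1/2}$. We have
\begin{equation}\label{sep}
\dist(\beta_0q,\Z)\ge\kappa_0/q\qquad\text{for }1\le q\le Q' .
\end{equation}
Otherwise $\beta_0$ would lie in a bad interval of the first kind, of generation at most $k$ and longer than $I_k$, and $I_k$ would not be good. If the interval with indices $(j,l)$ and generation $k+1$ meets $I'$, then $Q\le j<Q\sqrt R$ and
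\[
|\beta_0(j+d)-l|\le\frac\kappa j+\frac{\mu_j}{R^{k+1}}+\frac{C_0\beta_0}j\lesssim\frac\lambda Q .
\]
Cover the range of $j$ by at most $C\sqrt\lambda$ intervals of length $Q'$. For $j$ in one of them, the numbers $\beta_0j-l$ are separated by $\min(1,\kappa_0/Q')$, because of \eqref{sep}. So each of these intervals accounts for at most
\[
C\big(1+(\lambda/Q)(1+Q')\big)\lesssim\sqrt\lambda
\]
pairs $(j,l)$. In total at most $C\lambda$ bad intervals meet $I'$, and each has $|B|/|I'|\lesssim\kappa/\lambda$. They contribute at most $C\lambda(\kappa/\lambda)^{3/4}=C\lambda^{-1/8}\le\pi_0/4$.

Thus every good interval contains two disjoint good intervals of the next level, and this produces a Cantor set. No point of it lies in a bad interval $B$, since otherwise $|B|/|I_k|\to\infty$ along its nested sequence. As $\kappa\le\kappa_0$, every such point satisfies \eqref{NR}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:end}

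Let $I_\e$ be the set of $b\in I$ for which $\beta=\lambda S(b)/(2\pi\sqrt{\av G})$ satisfies \eqref{NR}. The numbers $\mu_j$ depend on $\e$ but not on $b$. The map $b\mapsto\beta$ is monotone on $I$, with $|d\beta/db|\gtrsim\lambda$. So (i) follows from \eqref{weyl} and Proposition \ref{arith}.

Let $b\in I_\e$ and let $U$ be given by Proposition \ref{NM}. Since $R_0=0$, the function $\chi^\flat=\chi\circ\Psi^{-1}$, evaluated at $t=\sqrt\e\,\omega\st$, solves \eqref{lag}. It is even and has period $\mathsf T=2\pi/(\sqrt\e\,\omega)$. The bound $\|U-U_0\|_{2m}\lesssim\e^{2/3}$, together with $|D_Y\chi|\lesssim\e$, gives the three estimates in (ii) and the lower bounds on $\chi$ and $J$. The operator $D_t$ preserves $\A_0$, and $\chi$, $D_Y\chi$, $D_Y^2\chi$ belong to $\A_0$. Hence the solution is smooth for $0<r<1$, and it has the stated bounds up to $r=1$.

To see that it is smooth at the centre, write it again as $\chi(\st,x)$ with $x=r^2$. Then
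\[
\partial_x(p_0J^{-\gamma})=-\frac{\rho_0}{2\chi^2}\big(\chi_{\st\st}+G\chi^{-2}\big),\qquad\chi^3=3\int_0^1J(\st,v^2x)\,v^2\,dv .
\]
If $\chi$ and all its time derivatives are $C^k$ in $x$ near $0$, these identities show that $J$, and then $\chi$, have the same property with $k+1$. This proves smoothness.

If $\mathsf T$ were not the minimal period, there would be a period in $[\mathsf T/3,\mathsf T/2]$. This contradicts the first estimate in (ii), because $a_b$ stays a fixed distance below $b$ on $[T(b)/3,T(b)/2]$.

Finally, since $R_1=R_2=0$, formula \eqref{C} shows that the sound rays are the lines $ds=\pm\beta^{-1}dz$, where $z=2\arcsin\sqrt y\in[0,\pi]$. A trip from the centre to the surface and back increases $s$ by $2\pi/\beta$. As $t-s$ is bounded, the mean duration of successive trips is $\mathsf T/\beta$. This duration and $\mathsf T$ are determined by the solution and do not change under translations in time. So the solution determines $\beta$, and hence $b$. This proves (iii). \qed

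\end{document}
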